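# Zero-freeness is equivalent to bounded total influence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize zero-freeness for permissive spin systems on arbitrary graphs of bounded degree. The pinned partition functions have no zeros near given real weights if and only if the total influence of each vertex is bounded. Both properties are also equivalent to coupling independence, to exponential decay of total influence, to contraction of a block recursion, and to the existence of a local exact sampler. It suffices to check them on balls of bounded radius. Along Barvinok's interpolation paths they are equivalent to zero-freeness in a single variable. Strong spatial mixing is equivalent to them on trees, and strictly weaker in general.

## 1. Introduction

### 1.1 Previous work

Shao and Sun [SS] sought to connect two ways of saying that a spin system has no phase transition: decay of correlations and absence of complex zeros. They showed that, for 2-spin systems, contraction of Weitz's tree recursion is sufficient for both. On $\mathbb Z^d$, Dobrushin and Shlosman [DS] proved an equivalence, but their proof uses polynomial volume growth. For general graphs of bounded degree, the best results are one-way implications.

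- Zero-freeness along a path from a trivial parameter implies spatial mixing in several models (Gamarnik [G], Regts [R], Shao–Ye [SY]).
- Multivariate zero-freeness implies bounded total influence (Alimohammadi–Anari–Shiragur–Vuong [AASV], Chen–Liu–Vigoda [CLV2]).
- For the hard-core model, spatial mixing on all self-avoiding-walk trees implies zero-freeness, and the converse is false (Peters–Regts–Reppekus [PRR]).
- Coupling independence implies an FPTAS (Chen–Feng–Guo–Zhang–Zou [CFGZZ]).
- Coupling independence implies zero-freeness for antiferromagnetic Potts and related models (Shao–Shi [ShSh]). That paper also reports independent work of Liu, Wang, Yin, Yoshida, Yu and Zhang, which covers strictly positive spin systems.

We give necessary and sufficient conditions. The main step is to show that bounded total influence, which concerns only pairs of spins, implies coupling independence.

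### 1.2 Definitions

Fix $q\ge2$, $\Delta\ge3$ and $b\in(0,1]$. A *system* is a finite graph $(V,E)$ of maximum degree at most $\Delta$, with vertex weights $a_v(c)$ and edge weights $A_{uv}(c,c')=A_{vu}(c',c)$, where $c,c'\in[q]$. All weights lie in $\{0\}\cup[b,1]$.

We assume that the system is *permissive*: for every $v$ and all spins $\sigma_u$ of its neighbours, some $c$ has $a_v(c)\prod_{u\sim v}A_{vu}(c,\sigma_u)>0$. After rescaling, this covers all models with positive weights, all 2-spin systems with $\beta,\lambda\ge0$ and $\gamma>0$, and proper colourings with $q\ge\Delta+1$.

A *pinning* is any $\tau\in([q]\cup\{*\})^V$. A vertex $v$ is *free* if $\tau_v=*$. Two pinnings are *adjacent* if they differ at one vertex. We write $\tau[v\leftarrow c]$ for $\tau$ with its value at $v$ replaced by $c$. Put
$$Z^\tau=\sum_{\sigma\in[q]^V\text{ extending }\tau}\ \prod_{v\text{ free}}a_v(\sigma_v)\prod_{uv\in E:\ u\text{ or }v\text{ free}}A_{uv}(\sigma_u,\sigma_v).$$
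A greedy assignment shows that $Z^\tau>0$. Let $\mu^\tau$ be the corresponding probability measure on $[q]^V$, with marginals $\mu^\tau_v$.

Write $\mathbf 1_{v,c}$ for the indicator of $\sigma_v=c$, $\|\cdot\|$ for the $\ell_1$ norm on $\mathbb C^q$, and $\mathcal W$ for the Wasserstein distance in the Hamming metric. The *total influence* is
$$\chi(\tau)=\max_{v,c}\sum_{u,c'}\big|\mathrm{Cov}^\tau(\mathbf 1_{v,c},\mathbf 1_{u,c'})\big|.$$
Boundedness of $\chi$ is the usual $\ell_\infty$ form of spectral independence.

A family of systems has *strong spatial mixing* (SSM) if there are $M,\alpha>0$ such that $\|\mu_v^\tau-\mu_v^{\tau'}\|\le Me^{-\alpha r}$ whenever $\tau,\tau'$ agree at all vertices at distance less than $r$ from $v$.

### 1.3 Results

**Theorem 1.** For any family $\mathcal F$ of systems, the following are equivalent. Each condition asserts the existence of positive constants ($M,\alpha,\delta$ or $R$) that work for all systems in $\mathcal F$, all pinnings $\tau$ and all free vertices $v$.

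- **(I) Bounded total influence.** $\chi(\tau)\le M$.
- **(CI) Coupling independence.** $\mathcal W(\mu^\tau,\mu^{\tau'})\le M$ for adjacent $\tau,\tau'$.
- **(D) Decay of total influence.** For all $r\ge1$,
$$\sum_{u:\,d(u,v)\ge r}\ \max_{c\in[q]\cup\{*\}}\|\mu_v^{\tau[u\leftarrow c]}-\mu^\tau_v\|\le Me^{-\alpha r}.$$
- **(R) Contraction.** The radius-$R$ block recursion $F$ of Section 4 satisfies $\|Fx-m\|\le\frac12\|x-m\|$. Here $m$ is the table of true marginals and $x$ is any table of probability vectors.
- **(Z) Zero-freeness in the fields.** $\mathbb E^\tau\prod_u(1+z_{u,\sigma_u})\ne0$ whenever all $|z_{u,c}|\le\delta$.
- **(Z+) Zero-freeness in all weights.** $Z^\tau$ remains nonzero when every weight, including every zero weight, is changed by an arbitrary complex number of modulus at most $\delta$.
- **(S) Local exact sampling.** A randomized algorithm outputs an exact sample from $\mu_v^\tau$ after reading at most $M$ coordinates of $\tau$ in expectation.

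These conditions imply SSM, a deterministic FPTAS for the partition function, and an exact sampler for the Gibbs measure with expected running time $O(|V|)$.

Running times count arithmetic operations. In particular, zero-freeness near the target weights alone gives an FPTAS and SSM. No zero-free path to an easy point is needed.

**Theorem 2 (locality).** For every $\chi_0$ there are $R_0$ and $M$, depending only on $\chi_0,q,\Delta,b$, with the following property. Suppose a system has $\chi(\tau)\le\chi_0$ for every $\tau$ whose free vertices lie in a ball of radius $R_0$. Then $\chi(\tau)\le\chi_0+1$ for all $\tau$, and (CI) holds with constant $M$.

Barvinok's method uses only one complex variable. Its two standard interpolations $\mathcal F_z$ are:

- *Temperature:* replace every edge weight $A$ by $1-z+zA$.
- *Field:* assuming that all $a_v(1)$ and $A_{vu}(1,c)$ are positive, multiply $a_v(c)$ by $z$ for every $c\ne1$.

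**Theorem 3 (one variable suffices).** For either interpolation, the polynomials $Z^\tau(z)$ have a common zero-free complex neighbourhood of $[0,1]$ if and only if $\mathcal F_z$ satisfies (I) for every $z\in[0,1]$.

For example, take any bounded-degree class of graphs closed under induced subgraphs. The first positive accumulation point of the zeros of its independence polynomials is exactly the first fugacity at which the hard-core total influence is unbounded. By [CLV1], one-variable zero-freeness also implies $O(n\log n)$ mixing of Glauber dynamics, provided the dynamics is irreducible under every pinning.

**Theorem 4 (the role of SSM).**

(a) Fix one vector $a$ and one symmetric matrix $A$, permissive on all graphs of maximum degree at most $\Delta$. SSM holds on the trees of maximum degree at most $\Delta$ if and only if, for some $g$, the conditions of Theorem 1 hold on the graphs of maximum degree at most $\Delta$ and girth at least $g$.

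(b) There is a family of Ising systems, with non-uniform couplings, that has SSM and fails the conditions of Theorem 1.

The transfer from trees to large girth in [CLMM] assumes both SSM and decay of total influence on trees. Part (a) removes the second assumption.

Theorem 1 also applies to proper colourings. They satisfy (CI) on all graphs of maximum degree at most $\Delta$ when $q\ge11\Delta/6$, and when $q\ge1.809\Delta$ with $\Delta\ge125$ [CFGZZ]. We obtain SSM and linear-time exact sampling in these ranges, with no assumption on growth or girth.

## 2. Local facts

The letter $C$ denotes constants depending only on $q,\Delta,b$ and on any subscripts. We use the standard bound that at most $(e\Delta)^k$ connected sets of $k$ vertices contain a given vertex.

For a free vertex $v$,
$$\mu_v^\tau(c)=\ell^\tau_v(c)\,\frac{Z^{\tau[v\leftarrow c]}}{Z^\tau},\qquad \ell_v^\tau(c)=a_v(c)\prod_{u\sim v\text{ pinned}}A_{vu}(c,\tau_u).\tag{1}$$
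Call $c$ *feasible* if $\ell_v^\tau(c)>0$. In that case $\mu^{\tau[v\leftarrow c]}=\mu^\tau(\cdot\mid\sigma_v=c)$.

Every feasible spin has probability at least $p:=b^{(\Delta+1)^2}q^{-\Delta-1}$. To see this, take a configuration of positive weight, set $\sigma_v=c$, and greedily reassign the free neighbours of $v$. This map loses at most a factor $b^{(\Delta+1)^2}$ in weight and is at most $q^{\Delta+1}$-to-one.

Expanding the covariances gives
$$\chi(\tau)\le1+\max_{v,c}\sum_{u\ne v\text{ free}}\max_{c'}\big|\mu_v^{\tau[u\leftarrow c']}(c)-\mu_v^\tau(c)\big|.\tag{2}$$

The next lemma handles hard constraints.

**Lemma 5.** Let $\tau,\tau'$ differ only on $K$, and let $N$ be the set of free vertices at distance exactly 2 from $K$, so that $|N|\le\Delta^2|K|$. The laws of $\sigma_N$ under $\mu^\tau$ and $\mu^{\tau'}$ have the same support. Each $\eta$ in this support has probability at least $p^{|N|}$. Given $\sigma_N=\eta$, the two measures agree on the vertices at distance at least 2 from $K$.

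*Proof.* As in (1), $\eta$ has positive probability exactly when it gives positive weight to the vertices of $N$, the edges inside $N$, and the edges from $N$ to pinned vertices. None of these touches $K$. The lower bound follows from the chain rule, and the last claim is the Markov property. ∎

For $U\subseteq V$, take the following maxima over pinnings whose free sets lie in $U$. In them, $\tau,\tau'$ are adjacent and $f$ is 1-Lipschitz in the Hamming metric:
$$\chi_U=\max\chi(\tau),\qquad \Gamma_U=\max|\mathrm{Cov}^\tau(\mathbf 1_{v,c},f)|,$$
$$I_U=\max\sum_{u\in V} d_{TV}(\mu_u^\tau,\mu_u^{\tau'}),\qquad W_U=\max\mathcal W(\mu^\tau,\mu^{\tau'}).$$
By duality, $W_U$ is the maximum of $|\mathbb E^\tau f-\mathbb E^{\tau'}f|$ over 1-Lipschitz $f$. Likewise $I_U$ is this maximum over *additive* functions, meaning $f=\sum_uf_u(\sigma_u)$ with $0\le f_u\le1$.

**Lemma 6.** $I_U\le C(1+\chi_U)$ and $W_U\le C(1+\Gamma_U)$.

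*Proof.* Let $f$ be 1-Lipschitz, and apply Lemma 5 to adjacent $\tau,\tau'$. Pinning a free vertex to a feasible spin changes the mean of $f$ by at most $\Gamma_U/p$. Hence
$$|\mathbb E^\tau[f\mid\eta]-\mathbb E^\tau f|\le\Delta^2\Gamma_U/p.$$
Lemma 5 also gives $|\mathbb E^{\tau'}[f\mid\eta]-\mathbb E^\tau[f\mid\eta]|\le\Delta+1$. Average over $\eta$ drawn from $\mu^{\tau'}$. For additive $f$, the same proof works with $\chi_U$ in place of $\Gamma_U$. ∎

We now turn a coupling bound into a bound on the influence received by a vertex. The first paragraph of the proof is the shell argument of [CFGZZ].

**Lemma 7.** There is $C_1=C_1(q,\Delta,b)\ge1$ such that the following holds. Let $\rho$ have free set in $U$, let $v$ be free, and let $r\ge3$. There are numbers $\xi_u\ge0$, indexed by the $u$ with $d(u,v)\ge r$, such that
$$\sum_u\xi_u\le C\,W_U\,2^{-r/\lceil2W_U\rceil}\qquad\text{and}\qquad\|\mu_v^{\rho'}-\mu_v^\rho\|\le C_1^{|K|}\sum_{u\in K}\xi_u$$
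whenever $\rho'$ differs from $\rho$ only on a set $K$ at distance at least $r$ from $v$.

*Proof.* Consider two pinnings with the same free set, contained in $U$, that differ only at a vertex $x$. Minimize over couplings the expected number of disagreements at distance more than $r$ from $x$. Let $\omega(r)$ be the maximum of this quantity over all such pairs. Then $\omega$ is nonincreasing and at most $W_U$. Put $k=\lceil2W_U\rceil$ and let $r\ge k$. In an optimal Hamming coupling, some sphere around $x$ of radius $j\in[1,k]$ has at most $1/2$ disagreements in expectation. Keep this coupling on the ball of radius $j$. The conditional law outside the ball depends on the ball only through the spins on that sphere. Changing these spins one at a time, we can recouple the outside at a cost of at most $\omega(r-j)$ per disagreement on the sphere. Thus $\omega(r)\le\frac12\omega(r-k)$, and so $\omega(r)\le W_U2^{-\lfloor r/k\rfloor}$ for all $r\ge0$.

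For each pair $c,c'$ of feasible spins at $v$, couple $\mu^{\rho[v\leftarrow c]}$ and $\mu^{\rho[v\leftarrow c']}$ with at most $\omega(r-3)$ expected disagreements beyond distance $r-3$. Let $\xi_u$ be the expected number of disagreements within distance 2 of $u$, summed over these couplings. This gives the first bound.

Now apply Lemma 5 to $\rho,\rho'$. Let $h(\eta)$ be the common law of $\sigma_v$ given $\sigma_N=\eta$. Since $\mu_v^{\rho'}$ is a mixture of the $h(\eta)$,
$$\|\mu_v^{\rho'}-\mu_v^\rho\|\le\max_\eta\|h(\eta)-\mu_v^\rho\|\le p^{-|N|}\,\mathbb E^\rho\|h(\sigma_N)-\mu_v^\rho\|.$$
The last expectation is the $\ell_1$ distance between the joint law of $(\sigma_v,\sigma_N)$ and the product of its marginals. Conditioning on $\sigma_v$ instead, we bound it by
$$2\max_{c,c'}d_{TV}\big(\mu_N^{\rho[v\leftarrow c]},\mu_N^{\rho[v\leftarrow c']}\big)\le2\sum_{u\in K}\xi_u.\qquad∎$$

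Taking $U=V$ and $K=\{u\}$ proves **(CI) ⇒ (D)**.

## 3. From influences to couplings

We first prove a coupling bound that grows very slowly with the volume. Inside a large ball, Lemma 7 then makes the influence of the boundary small. A covariance inequality carries this estimate to the whole graph.

Both the coupling bound and the covariance inequality reveal spins at random times and stop when the unrevealed vertices form small components. This device is familiar from mixing-time proofs [CLV1, CE].

**Lemma 8.** If $I_U\le I$, then $W_U\le C_I\log\log(|U|+16)$.

*Proof.* Let $W(n)$ be the maximum of $W_{U'}$ over $U'\subseteq U$ with $|U'|\le n$. Then $W(n)\le n+1$. By convexity, it suffices to consider adjacent $\tau,\tau'$ with the same free set, of size at most $n$, where $n\ge2$.

Give the free vertices independent exponential clocks of rate 1. Start from $(\tau_0,\tau_0')=(\tau,\tau')$. When the clock of $u$ rings, pin $u$ in both pinnings, using a maximal coupling of its two current marginals. Then $\mu^\tau=\mathbb E\mu^{\tau_t}$ and $\mu^{\tau'}=\mathbb E\mu^{\tau'_t}$.

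Let $D_t$ be the number of vertices at which $\tau_t$ and $\tau'_t$ differ. By the triangle inequality, $D_t$ increases at rate at most $ID_t$. Hence $\mathbb ED_t\le e^{It}$.

Take $t=\log(e^2\Delta)$ and $k=\lceil2\log n\rceil$. The probability that the remaining free vertices have a component of size more than $k$ is at most $n(e\Delta e^{-t})^k\le1/n$. If they have none, changing one pinned spin affects only the adjacent free components, which contain at most $\Delta k$ vertices. In that case $\mathcal W(\mu^{\tau_t},\mu^{\tau'_t})\le D_tW(\Delta k)$. Therefore
$$W(n)\le e^{It}\,W(\Delta\lceil2\log n\rceil)+2.$$
Apply this inequality twice, and then use $W(n)\le n+1$. ∎

For a real function $g$ on $[q]^V$, put $\psi_g(\rho)=\sum_{u,c}|\mathrm{Cov}^\rho(g,\mathbf 1_{u,c})|$.

**Lemma 9 (covariance inequality).** Let $\tau$ have free set $U$, and suppose $I_{U\setminus\{w\}}\le I$ for all $w\in U$. For $T>0$ define
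$$\mathcal E_T(g)=\sum_{K\subseteq U\text{ connected}}|K|e^{-T|K|}\ \mathbb E^\tau\big|g-\mathbb E^\tau[g\mid\sigma_{V\setminus K}]\big|.$$
Then, for every 1-Lipschitz $f$,
$$\psi_g(\tau)\le e^{2IT}\mathcal E_T(g),\qquad|\mathrm{Cov}^\tau(g,f)|\le(T+1)e^{2IT}\,W_U\,\mathcal E_T(g).$$

*Proof.* Draw $\sigma\sim\mu^\tau$ and reveal each free spin at an independent exponential time of rate 1. The resulting pinning $\tau_t$ is a finite Markov chain with generator
$$\mathcal AH(\rho)=\sum_{w\text{ free}}\Big(\sum_c\mu_w^\rho(c)H(\rho[w\leftarrow c])-H(\rho)\Big).$$
Put $\Phi(t)=\mathbb E\psi_g(\tau_t)$.

*Late times.* Let $u$ lie in a free component $K$ of $\tau_t$. Under $\mu^{\tau_t}$, the spin $\sigma_u$ is independent of $\sigma_{V\setminus K}$. Hence
$$\mathrm{Cov}^{\tau_t}(g,\mathbf 1_{u,c})=\mathbb E^{\tau_t}\big[(g-\mathbb E^\tau[g\mid\sigma_{V\setminus K}])\mathbf 1_{u,c}\big].$$
The clocks are independent of $\sigma$, and a given $K$ is a component with probability at most $e^{-t|K|}$. Summing over $u$ and $c$ gives
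$$\Phi(t)\le\mathcal E_t(g)\le e^{-(t-T)}\mathcal E_T(g)\qquad(t\ge T).\tag{3}$$

*Early times.* For any function $f$, let $H_f(\rho)=\mathrm{Cov}^\rho(g,f)$. The law of total covariance gives
$$\mathcal AH_f(\rho)=-\sum_{w\text{ free}}\ \sum_{c\text{ feasible}}\mathrm{Cov}^\rho(g,\mathbf 1_{w,c})\big(\mathbb E^\rho[f\mid\sigma_w=c]-\mathbb E^\rho f\big).\tag{4}$$
Fix $\rho$. Choose signs in $f=\sum_{u,c}\pm\mathbf 1_{u,c}$ so that $H_f(\rho)=\psi_g(\rho)$. Since $H_f\le\psi_g$ at every pinning, $\mathcal A\psi_g(\rho)\ge\mathcal AH_f(\rho)$.

Up to an additive constant, this $f$ is twice an additive function. Also, $\mathbb E^\rho f$ is an average of the $\mathbb E^{\rho[w\leftarrow c']}f$. So the last factor in (4) has modulus at most $2I_{U\setminus\{w\}}\le2I$. It follows that $\Phi'\ge-2I\Phi$, and therefore
$$\Phi(t)\le e^{2IT}\Phi(T)\le e^{2IT}\mathcal E_T(g)\qquad(t\le T).\tag{5}$$
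Taking $t=0$ proves the first claim.

If $f$ is 1-Lipschitz, (4) gives $|\mathcal AH_f|\le W_U\psi_g$. Since $\mathbb EH_f(\tau_t)\to0$ as $t\to\infty$, we get $|H_f(\tau)|\le W_U\int_0^\infty\Phi(t)\,dt$. Now use (3) and (5). ∎

**Proof of Theorem 2.** By Lemma 6, choose $I$ so that $\chi_U\le\chi_0+1$ implies $I_U\le I$. Choose $T$ so that $\sum_{k\ge1}k(e\Delta C_1e^{-T})^k\le1$. Assume the hypothesis for balls of radius $R\ge2$. We show that the conclusions hold when $R$ is large enough.

Fix a pinning $\tau$ with free set $U$, a vertex $v\in U$ and a spin $c$. Let $B$ be the ball of radius $R$ around $v$. For a configuration $\sigma$, let $\rho(\sigma)$ be the pinning that has free set $U\cap B$ and agrees with $\sigma$ elsewhere. Put $g(\sigma)=\mu_v^{\rho(\sigma)}(c)$. The law of total covariance gives, for every $f$,
$$\mathrm{Cov}^\tau(\mathbf 1_{v,c},f)=\mathbb E^\tau\,\mathrm{Cov}^{\rho(\sigma)}(\mathbf 1_{v,c},f)+\mathrm{Cov}^\tau(g,f).\tag{6}$$

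By hypothesis $I_B\le I$, so Lemma 8 gives $W_B\le C_I\log R$. Apply Lemma 7 to $\rho(\sigma)$ with $r=R+1$. It gives numbers $\xi_u(\sigma)$, for $u\notin B$, with
$$\sum_u\xi_u(\sigma)\le\varepsilon(R):=C_I(\log R)\,2^{-R/(C_I\log R)}.$$
If $\sigma'$ agrees with $\sigma$ outside $K$, then $|g(\sigma)-g(\sigma')|\le C_1^{|K|}\sum_{u\in K\setminus B}\xi_u(\sigma)$. Consequently
$$\mathcal E_T(g)\le\sum_{u\notin B}\mathbb E^\tau\xi_u\sum_{K\ni u\text{ connected}}|K|(C_1e^{-T})^{|K|}\le\varepsilon(R).$$
The constants $I$ and $T$ do not depend on $R$, and $\varepsilon(R)\to0$ as $R\to\infty$.

We prove $\chi(\tau)\le\chi_0+1$ by induction on $|U|$. The case $U=\emptyset$ is trivial. The induction hypothesis gives $I_{U\setminus\{w\}}\le I$ for all $w\in U$, so Lemma 9 applies. Sum the absolute values of (6) over $f=\mathbf 1_{u,c'}$. This gives
$$\chi(\tau)\le\chi_0+e^{2IT}\varepsilon(R),$$
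which is at most $\chi_0+1$ for large $R$.

Lemma 9 now applies to every pinning. Take $f$ to be 1-Lipschitz in (6). The first term has modulus at most $|B|\le\Delta^{R+1}$. By Lemmas 9 and 6,
$$\Gamma_V\le\Delta^{R+1}+(T+1)e^{2IT}\varepsilon(R)\cdot C(1+\Gamma_V).$$
For large $R$, the coefficient of $1+\Gamma_V$ is at most $1/2$. Since $\Gamma_V$ is finite, $\Gamma_V\le2\Delta^{R+1}+1$. Lemma 6 then bounds $W_V$. ∎

In particular, **(I) ⇒ (CI)**.

## 4. A contracting recursion and the proof of Theorem 1

A *table* $x$ assigns to each pair $(\tau,v)$, with $v$ free, a vector $x_{\tau,v}\in\mathbb C^q$ whose entries sum to 1. Put $\|x\|=\max\|x_{\tau,v}\|$, and use the same norm for differences of tables. The true table is $m_{\tau,v}=\mu_v^\tau$.

Fix $R\ge1$ and put $N=\Delta^R$. Given $(\tau,v)$, let $S$ be the set of free vertices at distance exactly $R$ from $v$, so that $|S|\le N$. Suppose $\rho$ is obtained from $\tau$ by pinning all but $k$ vertices of $S$. Define
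$$Y(\rho)=\mu_v^\rho\quad(k=0),\qquad Y(\rho)=\frac1k\sum_{u\in S\text{ free in }\rho}\ \sum_cx_{\rho,u}(c)\,Y(\rho[u\leftarrow c])\quad(k\ge1).$$
The *block recursion* is $(Fx)_{\tau,v}=Y(\tau)$. In words, we fill in the sphere in a uniformly random order using the estimates $x$, and then compute the marginal at the centre exactly.

The *terminal vectors*, those with $k=0$, depend only on the ball of radius $R$ around $v$. So each entry of $Fx$ is a polynomial of bounded size in the entries of $x$, with bounded coefficients computable from that ball. The map $F$ preserves tables of probability vectors. The law of total probability gives $Fm=m$.

**Lemma 10.** Assume (D). For every $\theta>0$ there is an $R$ such that every table satisfies
$$\|Fx-m\|\le\|x\|^N\theta\|x-m\|.\tag{7}$$
If each terminal vector is changed by at most $\zeta$ in norm, the bound increases by at most $\|x\|^N\zeta$.

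*Proof.* Let $e_k$ be the maximum of $\|Y(\rho)-\mu_v^\rho\|$ when $k$ vertices of $S$ are free. Then $e_0\le\zeta$. For each free $u\in S$,
$$\sum_cx_{\rho,u}(c)\mu_v^{\rho[u\leftarrow c]}-\mu_v^\rho=\sum_c(x-m)_{\rho,u}(c)\big(\mu_v^{\rho[u\leftarrow c]}-\mu_v^\rho\big).$$
Average over $u$ and apply (D):
$$e_k\le\|x\|e_{k-1}+\frac{Me^{-\alpha R}}k\|x-m\|.$$
Since $\|x\|\ge1$, it follows that
$$e_{|S|}\le\|x\|^N\big(\zeta+Me^{-\alpha R}(1+R\log\Delta)\|x-m\|\big).$$
Take $R$ large. ∎

The random order makes the loss $1+\log|S|$ rather than $|S|$. This is why exponential volume growth causes no difficulty.

**(D) ⇒ (R).** Tables of probability vectors have norm 1. Take $\theta=1/2$.

**(D) ⇒ (Z+).** Take $\theta=1/8$. Fix a perturbation of size at most $\delta\le b/2$, and scale it by $s\in[0,1]$. Call $s$ *good* if all $Z^\tau(s)$ are nonzero and the complex table $m(s)$ defined by (1) satisfies $\|m(s)-m\|\le1/N$. Clearly $0$ is good.

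Let $s$ be good. The law of total probability and the Markov property are algebraic identities. Hence $m(s)$ is a fixed point of the recursion with perturbed terminal vectors. These vectors come from systems of bounded size, whose unperturbed partition functions are bounded below. For small $\delta$, they therefore move by at most $C_R\delta$. Since $\|m(s)\|^N\le(1+1/N)^N<3$, Lemma 10 gives
$$\|m(s)-m\|\le3C_R\delta+\tfrac38\|m(s)-m\|.$$
Thus $\|m(s)-m\|\le5C_R\delta$. Choose $\delta<1/(5C_RN)$. Then the good set is open in $[0,1]$.

For good $s$ and a spin $c$ that is feasible at $s=0$, (1) gives
$$|Z^\tau(s)|\ge\tfrac12(b/2)^{\Delta+1}|Z^{\tau[v\leftarrow c]}(s)|.$$
Iterating until no vertex is free shows that $|Z^\tau(s)|$ is bounded away from zero on the good set. So the good set is also closed, and $s=1$ is good.

**(Z+) ⇒ (Z).** Multiplying $a_u(c)$ by $1+z_{u,c}$ is an allowed perturbation. We may take $\delta<1$, so that the factors at pinned vertices are nonzero.

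**(Z) ⇒ (I)** (cf. [AASV, CLV2]). Fix $v$, $c$ and signs $s_{u,c'}$ for $u\ne v$. For $|t|\le\delta$, let $P(t)$ be the complex probability of $\sigma_v=c$ under the fields $z_{u,c'}=ts_{u,c'}$. Varying $z_{v,c}$ shows that $1+zP(t)\ne0$ for all $|z|\le\delta$. Hence $|P(t)|<1/\delta$. Cauchy's estimate gives
$$\Big|\sum_{u\ne v,\,c'}s_{u,c'}\mathrm{Cov}^\tau(\mathbf 1_{v,c},\mathbf 1_{u,c'})\Big|=|P'(0)|\le\delta^{-2}.$$
Thus $\chi(\tau)\le1+\delta^{-2}$.

**(R) ⇒ (I).** Multiply each $a_u(c')$ by $1+ts_{u,c'}$, with arbitrary signs $s_{u,c'}$ and small real $t$. The new table $m(t)$ consists of probability vectors, and the terminal vectors move by at most $C_R|t|$. So $\|m(t)-Fm(t)\|\le C_R|t|$. By (R), $\|m(t)-m\|\le2C_R|t|$. Differentiating at $t=0$ gives $\chi(\tau)\le2C_R$.

**(R) implies SSM and an FPTAS.** Let $x^0$ be the table of uniform vectors. Then $\|F^kx^0-m\|\le2^{1-k}$. The entry $(F^kx^0)_{\tau,v}$ depends on $\tau$ only within distance $kR$ of $v$, which proves SSM. It can be computed with $e^{O(k)}$ operations. To approximate the partition function, pin the vertices one at a time to feasible spins and use (1). Each marginal used is at least $p$, so $k=O(\log(|V|/\epsilon))$ gives relative error $\epsilon$.

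**(D) ⇒ (S).** We use a subcritical recursion, in the spirit of [AJ]. Take $\theta=1/(16q)$ in Lemma 10, and let $\epsilon$ be a small constant. Let $y=F^kx^0$, with $k$ a constant chosen so that $\|y-m\|\le\epsilon^2$.

For a real vector $s=(s_{\tau,v,c})$, define
$$h(s)_{\tau,v}(c)=s_{\tau,v,c}-\frac1q\sum_{c'}s_{\tau,v,c'},\qquad P(s)=\frac{F(y+\epsilon h(s))-y}\epsilon.$$
The vector $s^*=(m-y)/\epsilon$ is a fixed point of $P$, and its entries lie in $[-1,1]$.

Each coordinate $P_i$ is a polynomial of bounded size that can be computed in constant time. Its constant term, and its coefficients of degree at least 2, are $O_R(\epsilon)$. By (7), the derivative of $F$ at $m$ has norm at most $\theta$. Also $\|h(s)\|\le2q\|s\|_\infty$. So the linear coefficients of $P_i$ have absolute sum at most $1/8+O_R(\epsilon^2)$. For small $\epsilon$, therefore,
$$\sum_{\text{monomials }Q}(1+\deg Q)\,|\text{coefficient of }Q\text{ in }P_i|\le\tfrac12.\tag{8}$$

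Define a random procedure $\mathrm{Est}(i)$ as follows. Choose a monomial of $P_i$ with probability equal to the absolute value of its coefficient. With the remaining probability, return 0. If a monomial is chosen, return the sign of its coefficient times the product of independent calls $\mathrm{Est}(j)$, one for each occurrence of a variable $s_j$.

By (8), a call makes at most $1/2$ direct recursive calls in expectation. The expected total number of calls is thus at most 2. The outputs lie in $\{-1,0,1\}$, and their means form a fixed point of $P$ with entries in $[-1,1]$. By (8) again, $P$ is $\frac12$-Lipschitz in the sup norm on this cube. So the means equal $s^*$.

To sample from $\mu_v^\tau$, fix a feasible spin $c_0$. Give every other feasible spin $c$ the probability $y_{\tau,v}(c)+\epsilon\,\mathrm{Est}(\tau,v,c)$, and give $c_0$ the remainder. If $2q\epsilon<p$, this is always a probability vector, and its mean is $\mu_v^\tau$. A draw from it is an exact sample, obtained in constant expected time. Sampling the vertices one after another gives an exact Gibbs sample in expected time $O(|V|)$.

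**(S) ⇒ (I).** Run the sampler on $\tau$ and on $\tau[u\leftarrow c']$ with the same randomness. The outputs agree unless the run on $\tau$ reads coordinate $u$. By (2), $\chi(\tau)\le1+M$.

This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 3

For each $z\in[0,1]$, the family $\mathcal F_z$ satisfies our standing assumptions, with $b$ depending on $z$. If each $\mathcal F_z$ satisfies (I), then (Z+) gives a zero-free disc around each $z$. This proves one direction.

Conversely, suppose that all $Z^\tau(z)$ are nonzero on the open $\delta$-neighbourhood $\Omega$ of $[0,1]$. We may assume $\delta<b/2$. Let $P_c^\tau(z)$ be the marginal of spin $c$ at a free vertex $v$, defined by (1). It is holomorphic on $\Omega$.

As in [R], we first bound the marginals and expand them in a power series. We then apply Markov's polynomial inequality to the coefficients, viewed as functions of the pinning. This inequality is a standard tool for bounding the sensitivity of Boolean functions [NS].

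**Step 1: the marginals are uniformly bounded on compact subsets of $\Omega$.** We use Cartan's extension of Montel's theorem ([Ca]; see [E] and [L, Ch. VIII]).

> Consider a sequence of tuples $(f_0,\dots,f_n)$, $n\ge2$, of nowhere vanishing holomorphic functions on the unit disc, with $\sum_jf_j=0$. Call an index set $J$ a *C-class* if there is $k\in J$ such that the ratios $f_j/f_k$ for $j\in J$ are locally uniformly bounded and $\sum_{j\in J}f_j/f_k\to0$ locally uniformly. Then, along some subsequence, either the full index set is a C-class or there are two disjoint C-classes.

By (1) and the choice of $\delta$, each $P_c^\tau$ is either identically zero or has no zeros in $\Omega\setminus\{0,1\}$. In the second case, $0<P_c^\tau(1/2)\le1$.

Take any sequence of systems, pinnings and free vertices. Pass to a subsequence on which the set of spins with nonzero marginal is fixed. If there is only one such spin, its marginal is 1. Otherwise, lift these marginals to the universal cover of $\Omega\setminus\{0,1\}$, which is a disc. Call the lifts $f_1,\dots,f_n$, and put $f_0=-1$.

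Every C-class contains the index 0. Otherwise $\sum_{j\in J}f_j/f_k\ge1$ at a fixed lift of $1/2$. So along a subsequence the full index set is a C-class, with some distinguished index $k$.

The functions $1/f_k$ are then locally uniformly bounded and nowhere zero, and have modulus at least 1 at the lift of $1/2$. By the theorems of Montel and Hurwitz, a further subsequence of them converges to a nowhere vanishing function. Along this subsequence $f_k$, and hence every $f_j$, is locally uniformly bounded.

The original sequence was arbitrary, so the marginals are uniformly bounded on compact subsets of $\Omega\setminus\{0,1\}$. The maximum principle extends the bound across 0 and 1.

**Step 2: the Taylor coefficients have low degree in $\tau$.** Fix the system, $v$ and $c$, and let $\tau$ range over the pinnings with $\tau_v=*$. Say that a function of $\tau$ has *degree at most $d$* if it is a sum of functions that each depend on at most $d$ coordinates.

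The power series whose $k$th coefficient has degree at most $(\Delta+1)k$, for every $k$, form a ring. An element of this ring with constant term 1 is invertible in it. We claim that $P_c^\tau(z)$ lies in the ring.

For the temperature interpolation, divide the numerator and denominator of the marginal by $\prod_{u\text{ free}}\sum_{c'}a_u(c')$. Both become expectations under a product measure. Expand the factors $1+z(A_e-1)$. The coefficient of $z^k$ is a sum over sets of $k$ edges, and each term depends on $\tau$ only at their endpoints.

For the field interpolation, divide instead by the weight of the configuration in which all free vertices have spin 1. The coefficient of $z^k$ is a sum over the sets of $k$ vertices that receive other spins. Each term depends on $\tau$ only at these vertices and their neighbours.

In both cases the denominator has constant term 1. This proves the claim.

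**Step 3: bounded functions of low degree have small total influence.** Let $G$ be real, of degree at most $d$, with $|G|\le M$. For any $\tau$ and any spins $c_u$,
$$\sum_{u\ne v}|G(\tau[u\leftarrow c_u])-G(\tau)|\le4d^2M.\tag{9}$$
To prove this, let $X$ be the set of $u$ for which the difference is positive. Change each $u\in X$ to $c_u$ independently with probability $s$, and let $Q(s)$ be the expected value of $G$. Then $Q$ is a polynomial of degree at most $d$, bounded by $M$ on $[0,1]$. The sum of the positive differences is $Q'(0)$, which is at most $2d^2M$ by Markov's inequality. The negative differences are treated in the same way.

**Conclusion.** Let $\varphi$ map the unit disc conformally onto the $\delta/2$-neighbourhood of $[0,1]$, with $\varphi(0)=0$. Write
$$P_c^\tau(\varphi(w))=\sum_{k\ge0}G_k(\tau)w^k.$$
By Step 1 and Cauchy's estimate, $|G_k|\le M$ for a uniform constant $M$. By Step 2, $G_k$ has degree at most $(\Delta+1)k$. Apply (9) to the real and imaginary parts of each $G_k$. At $z=\varphi(w)\in[0,1]$, inequality (2) then gives
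$$\chi(\tau)\le1+8M(\Delta+1)^2\sum_{k\ge1}k^2|w|^k.$$
This bound is finite and independent of the system and the pinning. ∎

## 6. Proof of Theorem 4

### Part (a)

Trees have infinite girth, so the "if" direction follows from Theorem 1.

For the other direction, it suffices to prove (D) on trees. Theorem 1 then bounds $\chi$ on trees by some $\chi_0$. In a graph of girth more than $2R_0+3$, every ball of radius $R_0+1$ induces a tree, so Theorem 2 applies.

Assume SSM on trees with rate $\alpha$. Root a tree at a free vertex $v$. For each $u$ at depth $r$, choose an alternative value in $[q]\cup\{*\}$. Let $\nabla_u$ denote the change caused by switching $\tau_u$ to that value. Put
$$J(r)=\sup\sum_{u\text{ at depth }r}\|\nabla_u\mu_v^\tau\|\qquad(r\ge1),$$
with the supremum over all trees, roots, pinnings and choices. Set $J(0)=J(-1)=2$. Then $J(r)\le2\Delta^r$ for $r\ge0$. We first prove
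$$\sum_{u\ne u'\text{ at depth }r}\|\nabla_u\nabla_{u'}\mu_v^\tau\|\le C\sum_{k=0}^{r-1}J(k-1)J(r-k-1)^2.\tag{10}$$

Group the pairs $u,u'$ by their last common ancestor $w$, which has some depth $k$. If $w$ is pinned, their contribution is zero. Otherwise, let $\nu_i$ be the marginal of the $i$th child of $w$ in its own subtree. The vertices $u$ and $u'$ affect two different vectors $\nu_i$. For each $i$, we have $\sum_u\|\nabla_u\nu_i\|\le J(r-k-1)$.

If $k=0$, then $\mu_v^\tau$ is a ratio of multilinear forms in the $\nu_i$, with denominator at least $b^{\Delta+1}$. Its second derivatives are bounded. This gives the term $k=0$ of (10).

If $k\ge1$, let $w^-$ be the parent of $w$. Let $\pi$ be the Gibbs measure with the subtree of $w$ deleted. Then
$$\mu_v^\tau(c)=\pi_v(c)+\frac{\mathrm{Cov}_\pi(\mathbf 1_{v,c},H(\sigma_{w^-}))}{\mathbb E_\pi H(\sigma_{w^-})},\qquad H(c')=\sum_{c''}A(c',c'')a(c'')\prod_i(A\nu_i)(c'').$$
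The function $H$ is multilinear in the $\nu_i$. By permissiveness, its values lie in $[b^{\Delta+1},q]$. So the second derivatives of $\mu_v^\tau$ in the $\nu_i$ are at most $C\kappa_w$, where
$$\kappa_w=\max_{c,c'}|\mathrm{Cov}_\pi(\mathbf 1_{v,c},\mathbf 1_{w^-,c'})|\le1.$$
For $k\ge2$, pinning $w^-$ separates $v$ from the deleted subtree. Hence $\kappa_w\le2\max_{c'}\|\mu_v^{\tau[w^-\leftarrow c']}-\mu_v^\tau\|$. For every $k\ge1$, the sum of $\kappa_w$ over depth $k$ is therefore at most $2\Delta J(k-1)$. This proves (10).

Now suppose $J(r)=O(e^{\vartheta r})$ for some $\vartheta\ge0$. Fix a spin $c$ and a sign. Let $X$ be the set of $u$ at depth $r$ for which $\nabla_u\mu_v^\tau(c)$ has that sign. Switch each $u\in X$ independently with probability $s$, and let $Q(s)$ be the expected marginal of $c$ at $v$. Then:

- $|Q'(0)|=\sum_{u\in X}|\nabla_u\mu_v^\tau(c)|$;
- $|Q(s)-Q(0)|=O(e^{-\alpha r})$, by SSM;
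- $|Q''|=O(re^{2\vartheta r})$ on $[0,1]$, by (10).

Taylor's formula with $s=e^{-(\vartheta+\alpha/2)r}$ gives
$$|Q'(0)|=O\big(e^{-\alpha r}/s+sre^{2\vartheta r}\big)=O\big(re^{(\vartheta-\alpha/2)r}\big).$$
Summing over spins and signs, we get $J(r)=O(e^{(\vartheta-\alpha/3)r})$. Start from $\vartheta=\log\Delta$. After finitely many repetitions the exponent is negative. Summing over depths gives (D). ∎

### Part (b)

Take square grids of side $2^{L-j}$, for levels $j=0,\dots,L$. Join each vertex $(x,y)$ below the top level to the vertex $(\lfloor x/2\rfloor,\lfloor y/2\rfloor)$ on the next level. The maximum degree is at most 9. Put the critical zero-field Ising model on level 0, and set all other weights equal to 1.

Spins above level 0 are independent of all other spins. Two vertices of level 0 at $\ell_\infty$ distance at most $2^j$ have graph distance at most $2j+2$. So pinnings that agree within graph distance $2j+2$ of a level-0 vertex $v$ agree on the box of radius $2^j$ around it.

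Ding, Song and Sun [DSS] proved that, in a ferromagnetic Ising model, the difference between the plus-boundary and minus-boundary magnetizations is largest when the external field is zero. Their theorem allows infinite fields, that is, pinnings. Together with monotonicity and Griffiths' inequality, it bounds the difference of our two marginals by a constant times the critical plus-boundary magnetization at the centre of a full box of radius $2^j$. That magnetization decays as a power of $2^j$ [DHN], hence exponentially in $j$. Thus the family has SSM.

The susceptibility of the critical planar Ising model is infinite. So, with no vertex pinned, $\chi\to\infty$ as $L\to\infty$, and (I) fails. ∎

This example uses non-interacting edges to shorten distances. It does not decide whether SSM implies zero-freeness for the hard-core model with uniform fugacity on arbitrary graph classes, which is the setting of [PRR]. Theorem 1 reduces the multivariate form of that question to a bound on real covariances.
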